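\documentclass[12pt,a4paper]{article}

\usepackage[margin=20mm,nohead]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{Def}{Definition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}{Question}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pX}{\mathsf{X}}
\newcommand{\pY}{\mathsf{Y}}
\newcommand{\pZ}{\mathsf{Z}}
\newcommand{\supp}{\operatorname{supp}}

\title{Quantum and classical local algorithms on sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider an optimization problem on a bounded-degree graph in which every vertex must decide after a constant number of rounds of communication with its neighbors.
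Classical algorithms of this kind can be extended by private randomness, shared randomness and preprocessing.
We compare these extensions with quantum communication, and we show that the gap is as large as possible.
For every $\eps>0$ there is a local problem on which a two-round quantum algorithm always has value $1$, while every classical algorithm, with all three extensions and any radius up to $c\log n$, has value at most $\eps$.
The same gap occurs for maximum independent set.
We also give bounded-degree instances of Max-XOR and of weighted maximum cut on which the quantum approximate optimization algorithm of constant depth beats all classical local algorithms.
\end{abstract}

\section{Introduction}

A local algorithm (LA) chooses an output at each vertex of a bounded-degree graph by looking only at a constant-radius neighborhood of that vertex.
In a random local algorithm (RLA), the vertices also carry independent random seeds.
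Equivalently, the vertices are processors that talk to their neighbors for a constant number of rounds \cite{Linial,NaSt}.
Such an algorithm is rarely optimal, so the relevant quantity is the best value that can be approached as the radius grows.
This quantity is important in parameter testing \cite{NgOn} and in the limit theory of sparse graphs, where RLAs appear as factors of iid processes \cite{HLS}.

Cs\'oka \cite{Csoka} studied how it depends on the details of the model.
He allowed the vertices to know the isomorphism type of the whole graph (preprocessing) and to share a random variable (mixing).
He proved that mixing can replace preprocessing in approximating the optimum, and he determined the inclusions between the resulting types of algorithms.
The strongest type is the preprocessed mixed random local algorithm (PMRLA).

There is one more natural extension.
In a quantum local algorithm (QLA), the processors may store and send qubits \cite{GKM}.
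Every constant-depth quantum circuit that follows the edges of the graph by a uniform local rule is of this type.
The best-known example is the quantum approximate optimization algorithm (QAOA) of constant depth \cite{FGG}.
Can a QLA reach a value that no classical local algorithm can approach, however large its radius?

Several quantum advantages are known for exact problems.
Building on \cite{Barrett}, Bravyi, Gosset and K\"onig \cite{BGK} separated quantum and classical shallow circuits, and Le Gall, Nishimura and Rosmanis \cite{LNR} separated $2$ quantum rounds from $\Omega(n)$ classical rounds.
In these problems, correctness is a global condition.
For locally checkable problems, Balliu et al.\ obtained a gap that is a function of the degree \cite{B25}, and then a gap between $O(\log n)$ and $\Omega(\log n\cdot\log^{0.99}\log n)$ rounds \cite{B26}.
Flin, Li and Suomela \cite{FLS} showed that every locally checkable problem of classical complexity $O(\log^* n)$ can be solved in $O(1)$ quantum rounds with high probability.
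None of these asymptotic gaps remains if the degree is fixed and an $\eps$ fraction of the local constraints may fail.
In that setting $O(\log n)$ classical rounds always suffice, and the problems of \cite{FLS} are solved by an RLA.
There are also negative results, for approximate coloring \cite{CR} and for linear programs \cite{LP}.

For QAOA, the comparison goes back to Hastings \cite{Hastings}, who suggested that classical local algorithms are likely to be at least as promising.
The lead has since changed hands several times; see \cite{BM,Basso,Apte,VKA}.
These works compare particular algorithms, or algorithms of the same radius.
To our knowledge, no quantum local algorithm was known to beat all classical ones by a fixed margin on any bounded-degree optimization problem.

In this paper, we show that this happens, and that the classical value can even be an arbitrarily small fraction of the quantum value.
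Our basic problem is a system of linear equations modulo $2$ that combines three commuting copies of the game Lights Out \cite{Sutner}.
The quantum algorithm measures a graph state, as in \cite{Barrett,BGK,LNR}.
This state is an analogue of the three-dimensional cluster state \cite{RBH} on a product of three graphs.

The main work is the classical lower bound, which takes place on a product of three regular trees.
We gradually resample the seeds of a nearly correct algorithm, and we show that its output can only change in a nearly trivial way.
This allows us to remove one of the trees, and after three such steps we arrive at the equation $0=1$.
The use of resampling comes from the overlap gap argument of Gamarnik and Sudan \cite{GS} and from Popa's deformation method \cite{Popa}.
The control on small changes is a measurable analogue of the decoding of product codes \cite{LTZ,GCZ}.
It rests on the sparseness of small factor of iid sets, which we derive from random regular graphs as in \cite{BS}.
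The finite decoding results do not apply to sets of constant density in a product, so we prove what we need directly.

Our degree bounds are very large constants, and we make no attempt to reduce them.
The results compare local algorithms only: the basic problem can be solved in polynomial time by Gaussian elimination.

\section{Model and results}\label{sec:model}

Graphs are finite and have bounded degree, unless stated otherwise.
Their edges may carry labels from a finite set, which the algorithms can read.
We write $B_r(v)$ for the radius-$r$ neighborhood of $v$, and $n$ for the number of vertices.
In a \textbf{local choice problem} \cite{Csoka}, we select an output at each vertex, possibly subject to local restrictions.
The value of a choice is the average over the vertices of a function of the outputs in a constant-radius neighborhood.
An algorithm is \textbf{correct} if it always obeys the restrictions.

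\begin{Def}
Give the vertices independent uniform seeds from $[0,1]$, and let $g$ be one more independent uniform variable.
In a \textbf{PMRLA} of radius $r$, the output at $v$ is a measurable function of $g$, of the isomorphism type of the whole graph, and of the isomorphism type of $B_r(v)$ together with its seeds.

In a \textbf{QLA} of radius $r$, every vertex starts with its seed and finitely many qubits in the state $|0\rangle$, and it numbers its edges in random order.
In each of $r$ rounds, it performs a local operation and sends classical and quantum messages to its neighbors.
Finally, it obtains its output by a local measurement.
All vertices run the same program, and there is no prior entanglement or shared randomness.
\end{Def}

We say that \textbf{classical algorithms achieve at most} $t$ on a family of instances if there is a $K$ with the following property.
For every $r\ge1$, the family has a member of size at most $K^r$ on which every correct PMRLA of radius $r$ has expected value at most $t$.
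Such a statement covers all constant radii, and also radii up to $c\log n$.

Now we define the basic problem.
A \textbf{colored graph} is a simple graph whose edges are labelled by $1$, $2$ and $3$.
Let $A_j$ be the identity matrix plus the adjacency matrix of color $j$, over $\F$.
A vertex $v$ with indicator vector $\one_v$ is \textbf{flat} if $A_iA_j\one_v=A_jA_i\one_v$ for all $i,j$.
A choice consists of three functions $z_1,z_2,z_3\colon V\to\F$, with no restrictions.
The \textbf{equation} of a flat vertex $v$ is
\begin{equation}\label{eq:main}
(A_1z_1+A_2z_2+A_3z_3)(v)=(A_1A_2A_3)_{vv}.
\end{equation}
One can think of a lamp and three switches at each vertex, where the $j$th switch toggles the lamp of that vertex and the lamps of its neighbors in color $j$.

\medskip\noindent
\textbf{Triple Lights Out Problem with range $R\ge0$.}
A vertex is \emph{happy} if all flat vertices within distance $R$ of it satisfy their equations.
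Maximize the fraction of happy vertices.

\begin{Theorem}\label{main}
There is a $\Delta$ such that the following hold for the Triple Lights Out Problem on the family of all colored graphs of maximum degree at most $\Delta$.
\begin{enumerate}[label=(\alph*)]
\item There is a QLA of radius $2$ that makes every vertex happy with probability $1$, for every $R$.
\item For $R=0$, classical algorithms achieve at most $1-c$, where $c>0$ is a constant.
For every $\eps>0$ and all sufficiently large $R$, they achieve at most $\eps$.
\end{enumerate}
\end{Theorem}

In the terminology of \cite{Csoka}, this problem is approximable in QLA but not in PMRLA.
The gap carries over to standard problems.

\begin{Theorem}\label{indep}
For every $\eps>0$ there is a family of unlabelled simple graphs of bounded degree on which a QLA finds a maximum independent set with probability $1$, while classical algorithms achieve at most $\eps$ times the maximum.
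\end{Theorem}

Let $\pX,\pY,\pZ$ be the Pauli matrices.
For an objective function $C$ of Boolean variables, \textbf{QAOA} of depth $p$ measures the state
\[
e^{-i\psi_p\sum\pX}e^{-i\varphi_pC}\cdots e^{-i\psi_1\sum\pX}e^{-i\varphi_1C}\,|+\cdots+\rangle
\]
in the computational basis.
We use the same angles $\varphi_j,\psi_j$ for all instances in a family.
For a system of equations, $C$ is the number of satisfied equations, and local algorithms run on the incidence graph of the variables and the equations.
For maximum cut, $C$ is the weight of the cut.

\begin{Theorem}\label{qaoa}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every $\eps>0$ there is a bounded-degree family of linear systems over $\F$ on which QAOA of depth one always satisfies at least a $1-\eps$ fraction of the equations, while classical algorithms achieve at most a $\frac12+\eps$ fraction.
\item There are $p$ and $c>0$ such that for every $\eps>0$ the following holds on some family of bounded-degree graphs with edge weights from a finite set of positive numbers.
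QAOA of depth $p$ finds a cut whose expected weight is at least $1-\eps$ times the maximum, while classical algorithms achieve at most $1-c$ times the maximum.
\end{enumerate}
\end{Theorem}

The constant $\frac12$ in (a) is what a random assignment achieves.
We prove Theorem~\ref{main} in Section~\ref{sec:proof}.
The other two theorems are proved in Section~\ref{sec:relations}, where we also consider noise and algorithms that make polynomially many adaptive probes.

\section{Proof of the main result}\label{sec:proof}

The lower bound follows from a statement about infinite graphs, in which the radius is not restricted at all.
Let $\Lambda_d$ be the group generated by $d$ involutions with no further relations.
Its Cayley graph is the $d$-regular tree.
Given degrees $d_1,d_2,\ldots$, put $\Gamma_k=\Lambda_{d_1}\times\cdots\times\Lambda_{d_k}$, and let $\Gamma_0$ be trivial.

A \textbf{Bernoulli space} of a countable group $\Gamma$ is a product space $X=\Omega^\Gamma$, where $\Omega$ is a standard probability space.
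It has the product measure $\mu$ and the action $(\gamma\omega)(\delta)=\omega(\delta\gamma)$.
It is also a Bernoulli space of every subgroup of $\Gamma$.
Let $L=L(X)$ be the space of measurable functions $X\to\F$, modulo null sets.
For a function or a tuple of functions $u$, put $\|u\|=\mu(\supp u)$, where $\supp u=\{u\neq0\}$.
On a Bernoulli space of $\Gamma_k$, define
\[
A_jf=f+\sum_s f\circ s\quad(j\le k),\qquad D_k(u_1,\ldots,u_k)=A_1u_1+\cdots+A_ku_k,
\]
where $s$ runs over the generators of the $j$th factor.
The operators $A_j$ commute, and we apply them to tuples coordinatewise.
We put $L^0=\{0\}$ and $D_0=0$.

\begin{Theorem}\label{general}
There are odd numbers $d_1,d_2,\ldots\ge3$ and positive numbers $\eps_0,\eps_1,\ldots$ such that, for every $k$, every Bernoulli space of $\Gamma_k$ and every $u\in L^k$,
\[
\|D_ku+1\|\ge\eps_k.
\]
\end{Theorem}

\subsection{Proof of Theorems~\ref{general} and~\ref{main}}

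We begin with a single tree.
Let $s_1,\ldots,s_d$ be the generators of $\Lambda_d$, let $s_0$ be the identity, and put $\ell=d+1$.
For a set $T$ and a point $p$, let $\deg_T(p)$ be the number of indices $0\le i\le d$ with $s_ip\in T$.
The integral of $\deg_T$ is $\ell\mu(T)$.
The first lemma says that if $T$ is small and $d$ is large, then most of this integral comes from points of degree one.

\begin{Lemma}\label{sparse}
For every $d\ge3$ there is a $\beta>0$ such that in every Bernoulli space of $\Lambda_d$,
\[
\int_{\{\deg_T\ge2\}}\deg_T\,d\mu\le13\mu(T)\qquad\text{whenever }\mu(T)\le\beta.
\]
\end{Lemma}

\begin{proof}
We first find an $\alpha>0$ such that
\begin{equation}\label{eq:sparse}
\sum_{i=1}^d\mu(U\cap s_iU)\le3\mu(U)\qquad\text{whenever }\mu(U)\le\alpha.
\end{equation}
Let $s_1,\ldots,s_d$ act on $m$ points as independent uniform perfect matchings.
Suppose that a set of $j\le m/8$ points spans at least $t=\lceil3j/2\rceil$ edges.
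There are at most $2^{dj}$ ways to select one half-edge from each of $t$ such edges.
If we expose the selected edges one by one, then each of them ends in the set with conditional probability at most $j/(m-2t)\le2j/m$.
So the probability that such a set of size $j$ exists is at most
\[
(em/j)^j\,2^{dj}\,(2j/m)^{3j/2}=\big(c_d\sqrt{j/m}\big)^j,
\]
where $c_d$ depends only on $d$.
For a small enough $\alpha$, the sum of these bounds over $1\le j\le2\alpha m$ tends to $0$.
Thus, with high probability, every set $U'$ of at most $2\alpha m$ points satisfies $\sum_{i\ge1}|U'\cap s_iU'|\le3|U'|$.

Let $U$ depend on finitely many coordinates, and let $\mu(U)<2\alpha$.
Give the $m$ points independent seeds $\omega(v)\in\Omega$, and put $U_m=\{v:(\omega(\delta v))_{\delta\in\Lambda_d}\in U\}$.
The random graph has $o(m)$ cycles of any fixed length with high probability.
So the law of large numbers gives $|U_m|/m\to\mu(U)$ and $|U_m\cap s_iU_m|/m\to\mu(U\cap s_iU)$ in probability.
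This proves the inequality in \eqref{eq:sparse} for such sets, and the general case follows by approximation.

Now put $\beta=\alpha/\ell$, $W=\{\deg_T\ge2\}\setminus T$ and $U=T\cup W$.
Then $\mu(U)\le\ell\mu(T)\le\alpha$.
Counting the edges between $W$ and $T$ in both directions, \eqref{eq:sparse} gives $4\mu(W)\le3\mu(T)+3\mu(W)$.
Hence $\mu(U)\le4\mu(T)$.
The integral in the lemma is at most $\int_U\deg_T\,d\mu\le\mu(T)+3\mu(U)\le13\mu(T)$.
\end{proof}

We choose the degrees one at a time, each much larger than the previous ones.
Fix $k\ge1$ and $d_1,\ldots,d_{k-1}$, and consider a Bernoulli space of $\Gamma_k$.
From now on, $d=d_k$, and $s_i$, $\ell$, $\deg_T$ and $\beta$ refer to the last factor.
We write $A=A_k$ and $D=D_{k-1}$.
An element of $L^k$ is a pair $u=(w,x)$ with $w\in L^{k-1}$ and $x\in L$, and
\[
D_ku=Dw+Ax.
\]
We measure its size by
\[
M(u)=\|x\|+\|w\|/\ell.
\]
Let $B$ consist of the identity and the generators of $\Gamma_{k-1}$, and put $b=|B|$ and $S^+=\bigcup_{\gamma\in B}\gamma S$.
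Then $\mu(S^+)\le b\mu(S)$, and $(Dw)(p)$ depends only on the values of $w$ on $Bp$.

The next lemma is the key step.
If $u$ is small and $Dw+Ax$ nearly vanishes, then $x$ is close to the image of $D$.
To find a preimage, we copy $w$ from a neighboring layer and cut it off along a set where it is rarely nonzero.

\begin{Lemma}\label{decode}
Let $\eta>0$, and let $d$ be large enough in terms of $b$ and $\eta$.
If $u=(w,x)$ satisfies $M(u)\le\beta/(7b\ell)$, then there is a $y\in L^{k-1}$ with
\[
\|y\|\le7b^2\ell M(u)\qquad\text{and}\qquad\|x+Dy\|\le\eta M(u)+\|D_ku\|.
\]
\end{Lemma}

\begin{proof}
Fix an integer $J\ge364b^3/\eta$, and assume that $\ell\ge14b^22^J/\eta$.
Put $e=D_ku$ and $T=(\supp w)^+$, so that $\mu(T)\le b\|w\|\le\beta$.
The sum of those $h\in\{2,4,\ldots,2^J\}$ that do not exceed a given number is at most twice that number.
Hence Lemma~\ref{sparse} gives
\[
\sum_{h\in\{2,4,\ldots,2^J\}}h\,\mu(\deg_T\ge h)\le2\int_{\{\deg_T\ge2\}}\deg_T\,d\mu\le26b\|w\|.
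\]
Choose the $h$ with the smallest summand, and let $H=\supp x\cup\{\deg_T\ge h\}$.
Then
\begin{equation}\label{eq:H}
h\mu(H)\le2^J\|x\|+26b\|w\|/J.
\end{equation}
Lemma~\ref{sparse} also gives $\mu(H)\le\|x\|+7b\|w\|\le7b\ell M(u)\le\beta$.
For $0\le i\le d$, define
\[
y_i=\one_{H^+}\cdot(w\circ s_i).
\]
Each $y_i$ satisfies $\|y_i\|\le b\mu(H)\le7b^2\ell M(u)$.
We bound the average of $\|x+Dy_i\|$ over $i$.

First let $p\in H$.
Then $Bp\subseteq H^+$, and $s_i$ commutes with $B$, so
\[
(Dy_i)(p)=(Dw)(s_ip)=e(s_ip)+(Ax)(s_ip).
\]
If $\deg_H(s_ip)=1$, then $(Ax)(s_ip)=x(p)$, because $x$ vanishes outside $H$.
So $(x+Dy_i)(p)\ne0$ implies that $e(s_ip)\neq0$ or $\deg_H(s_ip)\ge2$.
By Lemma~\ref{sparse}, the points of $H$ contribute at most
\[
\|e\|+\frac1\ell\int_{\{\deg_H\ge2\}}\deg_H\,d\mu\le\|e\|+\frac{13\mu(H)}{\ell}
\]
to the average.

Now let $p\notin H$, so that $x(p)=0$.
If $(Dy_i)(p)\ne0$, then some $\gamma\in B$ has $\gamma p\in H^+$ and $w(s_i\gamma p)\neq0$.
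Thus $p\in(H^+)^+$ and $s_ip\in T$.
The latter holds for fewer than $h$ indices $i$, as $p\notin H$.
So these points contribute at most $b^2\mu(H)h/\ell$.

Adding the two bounds and using \eqref{eq:H}, we find an $i$ with
\[
\|x+Dy_i\|\le\|e\|+\frac{14b^2h\mu(H)}{\ell}
\le\|e\|+\frac{14b^22^J}{\ell}\|x\|+\frac{364b^3}{J}\cdot\frac{\|w\|}{\ell}
\le\|e\|+\eta M(u).\qedhere
\]
\end{proof}

To iterate Lemma~\ref{decode}, we also have to make $w$ smaller.
For this we carry the following property through the induction.
\begin{itemize}
\item[$(P_k)$] There are $\rho_k>0$ and $C_k\ge1$ such that, on every Bernoulli space of $\Gamma_k$, every $u\in L^k$ with $\|u\|<\rho_k$ satisfies $\inf\{\|u'\|:D_ku'=D_ku\}\le C_k\|D_ku\|$.
\end{itemize}
The property $(P_0)$ is trivial.
For $k\ge1$, consider the subspace
\[
\mathcal K=\{(w,x)\in L^k:\ Dw+Ax=0,\ x\in D(L^{k-1})\},
\]
and put $N(u)=\inf\{M(u'):u'\in u+\mathcal K\}$.
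Then $N$ is subadditive, and $N\le M$.

\begin{Lemma}\label{gap}
Assume $(P_{k-1})$, and let $d$ be large enough.
Then there are $\rho>0$ and $C\ge1$ such that, on every Bernoulli space of $\Gamma_k$,
\[
N(u)<\rho\quad\Longrightarrow\quad N(u)\le C\|D_ku\|.
\]
In particular, $(P_k)$ holds.
\end{Lemma}

\begin{proof}
Take $d$ as in Lemma~\ref{decode} with $\eta=1/(2+2C_{k-1})$, and put
\[
\rho=\min\Big(\frac{\beta}{7b\ell},\ \frac{\rho_{k-1}}{8b^2\ell^2}\Big),\qquad C=2+4C_{k-1}.
\]
Let $e=D_ku$, and take any $u'=(w,x)\in u+\mathcal K$ with $M(u')<\rho$.
Lemma~\ref{decode} gives a $y$ such that $x'=x+Dy$ satisfies $\|x'\|\le\eta M(u')+\|e\|$.
Since $A$ commutes with $D$, we have $D(w+Ay)=e+Ax'$.
Moreover,
\[
\|w+Ay\|\le\|w\|+\ell\|y\|\le8b^2\ell^2M(u')<\rho_{k-1}.
\]
Our space is also a Bernoulli space of $\Gamma_{k-1}$.
So for every $\tau>0$, $(P_{k-1})$ gives a $w'$ with
\[
Dw'=e+Ax'\qquad\text{and}\qquad\|w'\|\le C_{k-1}\big(\|e\|+\ell\|x'\|\big)+\tau.
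\]
The pair $(w',x')$ lies in $u+\mathcal K$.
Letting $\tau\to0$, we obtain
\[
N(u)\le(1+C_{k-1})\|x'\|+C_{k-1}\|e\|\le\tfrac12M(u')+(1+2C_{k-1})\|e\|.
\]
Now let $M(u')$ tend to $N(u)$.
This gives $N(u)\le C\|e\|$.

Every $u\in L^k$ satisfies $\|u\|/\ell\le M(u)\le2\|u\|$.
Hence $(P_k)$ holds with $\rho_k=\rho/2$ and $C_k=\ell C$.
\end{proof}

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{general}}}]
Choose each $d_k$ odd and large enough for Lemma~\ref{gap}.
We use induction on $k$, starting from $\eps_0=1$.
Let $X=\Omega^{\Gamma_k}$, let $u=(w,x)\in L(X)^k$, and put $\eps=\|D_ku+1\|$.
With $\rho$ and $C$ as in Lemma~\ref{gap}, assume that $2C\eps<\rho$.

Consider the Bernoulli space $Y=(\Omega\times\Omega\times[0,1])^{\Gamma_k}$, and write its points as $(\omega,\omega',\xi)$.
For $t\in[0,1]$, let $\pi_t\colon Y\to X$ use the seed $\omega'(\delta)$ if $\xi(\delta)<t$, and the seed $\omega(\delta)$ otherwise.
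This map preserves the measure and commutes with $\Gamma_k$.
Therefore
\[
u_t=u\circ\pi_0+u\circ\pi_t\in L(Y)^k\qquad\text{satisfies}\qquad\|D_ku_t\|\le2\eps.
\]
If $f$ depends on $j$ coordinates, then $\|f\circ\pi_t+f\circ\pi_{t'}\|\le j|t-t'|$.
By approximation, $t\mapsto f\circ\pi_t$ is continuous for every $f\in L(X)$.
So $N(u_t)$ is a continuous function of $t$, and $N(u_0)=0$.
By Lemma~\ref{gap}, it takes no value in the interval $(2C\eps,\rho)$.
Hence $N(u_1)\le2C\eps$.
In particular, for every $\tau>0$ there is a $y\in L(Y)^{k-1}$ with
\begin{equation}\label{eq:rigid}
\big\|x(\omega)+x(\omega')+Dy\big\|\le2C\eps+\tau.
\end{equation}

For $0\le i\le d$, the map $\sigma_i(\omega,\omega',\xi)=(s_i\omega,\omega',\xi)$ preserves the measure on $Y$ and commutes with $\Gamma_{k-1}$.
Composing \eqref{eq:rigid} with it gives
\[
\big\|x(s_i\omega)+x(\omega')+D(y\circ\sigma_i)\big\|\le2C\eps+\tau.
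\]
We add these $\ell$ functions.
Since $\ell$ is even, the terms $x(\omega')$ cancel, and the terms $x(s_i\omega)$ add up to $(Ax)(\omega)$.
Consequently,
\[
w^*=w\circ\pi_0+\sum_{i=0}^dy\circ\sigma_i\qquad\text{satisfies}\qquad\|Dw^*+1\|\le\eps+\ell(2C\eps+\tau).
\]
But $Y$ is a Bernoulli space of $\Gamma_{k-1}$, so the left-hand side is at least $\eps_{k-1}$.
Letting $\tau\to0$, we see that the theorem holds with
\[
\eps_k=\min\Big(\frac{\rho}{2C},\ \frac{\eps_{k-1}}{1+2\ell C}\Big).\qedhere
\]
\end{proof}

We turn to the quantum algorithm.
On a colored graph, define a quadratic form of $x=(x_1,x_2,x_3)\in(\F^V)^3$ by
\[
q(x)=x_1^\top A_3x_2+x_1^\top A_2x_3+x_2^\top A_1x_3.
\]
The algorithm will output $z$ with probability
\begin{equation}\label{eq:law}
\Big(2^{-3n}\sum_x(-1)^{q(x)+x\cdot z}\Big)^2.
\end{equation}

\begin{Lemma}\label{quantum}
A QLA of radius $2$ samples from the distribution \eqref{eq:law}.
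Every $z$ of positive probability satisfies \eqref{eq:main} at all flat vertices.
\end{Lemma}

\begin{proof}
Each vertex $v$ prepares three qubits $x_1(v),x_2(v),x_3(v)$ in the state $|+\rangle$.
For each monomial $x_i(u)x_j(v)$ of $q$, where $i<j$, we apply a controlled-$\pZ$ gate to the two qubits.
If $u\neq v$, then $u$ and $v$ are adjacent.
In this case $u$ copies its qubit to an ancilla by a controlled-NOT gate and sends the ancilla to $v$.
The vertex $v$ applies the gate and sends the ancilla back, and $u$ undoes the copying.
All monomials can be handled in parallel, in two rounds.
The resulting state is $2^{-3n/2}\sum_x(-1)^{q(x)}|x\rangle$.
Applying a Hadamard gate to each qubit and measuring gives \eqref{eq:law}.

Let $v$ be flat, and put $a=(A_1\one_v,A_2\one_v,A_3\one_v)$.
The matrices are symmetric, so
\[
q(x+a)+q(x)+q(a)=x_1^\top(A_3a_2+A_2a_3)+x_2^\top(A_3a_1+A_1a_3)+x_3^\top(A_2a_1+A_1a_2)=0.
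\]
By flatness, each of the three terms of
\[
q(a)=\one_v^\top A_1A_3A_2\one_v+\one_v^\top A_1A_2A_3\one_v+\one_v^\top A_2A_1A_3\one_v
\]
equals $(A_1A_2A_3)_{vv}$, and hence so does $q(a)$.
Substituting $x+a$ for $x$ multiplies the sum in \eqref{eq:law} by $(-1)^{q(a)+a\cdot z}$.
So the sum vanishes unless $a\cdot z=q(a)$, which is the equation \eqref{eq:main}.
\end{proof}

Fix $d_1,d_2,d_3$ as in Theorem~\ref{general}, and put $\Gamma=\Gamma_3$.
A \textbf{product graph} is a Cartesian product $G=G_1\,\square\,G_2\,\square\,G_3$, where $G_j$ is a simple $d_j$-regular graph whose edges are properly labelled by the generators of $\Lambda_{d_j}$.
So $\Gamma$ acts on $V(G)$.
The color of an edge is the index of its factor.
All vertices of $G$ are flat, and the right-hand side of \eqref{eq:main} is always $1$.
In the lower bound, we even allow the algorithm to read the generator labels.

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{main}}}]
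Put $\Delta=d_1+d_2+d_3$.
Part (a) is Lemma~\ref{quantum}.

For (b), let $G$ be a product graph whose factors have girth greater than $2(r+R+1)+1$.
By the theorem of Erd\H{o}s and Sachs \cite{ES}, there are $d$-regular graphs of girth greater than $t$ on $O(d^t)$ vertices.
Their bipartite double covers have proper edge colorings with $d$ colors.
So we can take $|V(G)|\le K^r$, where $K$ depends only on $R$.

Every $(r+R+1)$-neighborhood in $G$ is isomorphic to the corresponding neighborhood in the Cayley graph of $\Gamma$.
Consider a PMRLA of radius $r$, and fix the value of $g$.
Then there is a single $u\in L([0,1]^\Gamma)^3$, depending only on the seeds within distance $r$ of the identity, such that the output at each $v$ is $u\big((\omega(\delta v))_{\delta\in\Gamma}\big)$.
Put
\[
E=\{D_3u\ne1\},\qquad F=\{\omega:\gamma\omega\notin E\text{ for all }\gamma\text{ of length at most }R\}.
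\]
Each vertex is happy with probability $\mu(F)$.
Theorem~\ref{general} gives $\mu(E)\ge\eps_3$, so $\mu(F)\le1-\eps_3$ if $R=0$.

For general $R$, let $P$ be the average of the operators $f\mapsto f\circ s$ over the generators of $\Lambda_{d_1}$, acting on real functions.
On the mean-zero functions in $L^2$ of a Bernoulli space, its norm is at most $\lambda=2\sqrt{d_1-1}/d_1<1$.
Indeed, this representation embeds in a multiple of the regular representation \cite[Section~2]{LN}, where the norm is $\lambda$ by Kesten's theorem \cite{Kesten}.
Since $\langle P^R\one_E,\one_F\rangle=0$, we get $\mu(E)\mu(F)\le\lambda^R\sqrt{\mu(E)\mu(F)}$.
Thus
\begin{equation}\label{eq:happy}
\mu(F)\le\lambda^{2R}/\eps_3,
\end{equation}
which is at most $\eps$ if $R$ is large.
These bounds do not depend on $r$ or $g$, so we may average over $g$.
\end{proof}

\begin{Remark}
The radius $c\log n$ in Theorem~\ref{main} has the right order.
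For fixed $\eps$, an RLA of radius $O(\log n)$ can split any bounded-degree graph into clusters of diameter $O(\log n)$ so that the expected fraction of edges between clusters is at most $\eps$ \cite{MPX}.
Solving the equations inside each cluster leaves only an $O(\eps)$ fraction of the vertices unhappy.
\end{Remark}

\section{The relations between quantum and classical local algorithms}\label{sec:relations}

Every RLA is a QLA, and Theorem~\ref{main} shows that some problems approximable in QLA are not approximable in any of the eight types of \cite{Csoka}.
On the other hand, quantum communication does not replace mixing.
The minimum integer cut problem is approximable with mixing but not in RLA \cite[Section~4]{Csoka}.
The proof of the latter statement uses only that distant outputs are independent and that the law of an output is determined by a bounded neighborhood.
Both facts hold for QLAs.
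So QLA and PMRLA are incomparable.

We now transfer the gap to other problems.
Each instance below is built from a product graph $G$ by placing bounded gadgets on its vertices and edges.
A PMRLA of radius $r$ on such an instance can be simulated by a PMRLA of radius $O(r)$ on $G$ that reads the generator labels.
Indeed, one uniform seed can be split into countably many independent ones, and for a gadget on an edge we can add seeds from the two endpoints modulo $1$.
So it is enough to turn a good solution of the instance into a good choice $z$ by a local rule.

For independent sets, we use the reduction of Feige, Goldwasser, Lov\'asz, Safra and Szegedy \cite{FGLSS}.
We add some vertices that allow the quantum algorithm to recover $G$.

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{indep}}}]
Choose $R$ so that the bound \eqref{eq:happy} is at most $\eps/2$.
For a vertex $v$ of a product graph $G$, let $\mathcal A_v$ be the set of assignments $a\colon V(B_{R+1}(v))\to\F^3$ that make $v$ happy.
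This is a nonempty affine space with more variables than equations, so $|\mathcal A_v|\ge2$.
We construct a graph $G^*$ in three steps.
\begin{enumerate}
\item Subdivide every edge of $G$.
Join each vertex $v$ of $G$ to eight new vertices $(v,c)$, $c\in\F^3$.
For each $a\in\mathcal A_v$, add a vertex $(v,a)$ and join it to $(u,a(u))$ for all $u\in V(B_{R+1}(v))$.
\item Attach between $1$ and $13$ leaves to each vertex present so far.
The number of leaves records the kind of the vertex, including the color of a subdivided edge and the value of $c$.
\item Give each $(v,a)$ a set of $m$ new \emph{heavy} neighbors.
Join the heavy neighbors of $(v,a)$ to those of $(v',a')$ whenever $a$ and $a'$ disagree at a common vertex.
\end{enumerate}
The number $n_0$ of leaves is at most $K_0n$, where $n=|V(G)|$ and $K_0$ does not depend on $m$.
Take $m\ge2K_0/\eps$.
Our family consists of the disjoint unions of the graphs $G^*$.

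An independent set contains at most $n_0$ vertices from the first two steps.
For each $v$, it contains heavy neighbors of at most one $(v,a)$.
So its size is at most $n_0+mn$.
Every vertex of $G^*$ can recognize its role locally, so a QLA can simulate the algorithm of Lemma~\ref{quantum} on $G$.
It then outputs all leaves, together with the heavy neighbors of each $(v,a)$ for which $a$ agrees with $z$.
This is an independent set of size $n_0+mn$.

Conversely, take any independent set.
The assignments $a$ that belong to its heavy vertices agree with each other.
Extended by zeros, they define a choice $z$ by a local rule, and $v$ is happy whenever one of its heavy vertices is selected.
So, if the girth of the factors is large enough, a classical algorithm has expected size at most $K_0n+\eps mn/2\le\eps mn$.
\end{proof}

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{qaoa}(a)}}]
Let $G$ be a product graph whose factors have girth greater than $2R+1$, where $R\ge1$.
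Let $\kappa\ge3$ be the common number of vertices of the neighborhoods $B_R(v)$.
The variables are the $3n$ coordinates of $z$.
We include the following equations, allowing repetitions.
\begin{enumerate}[label=(\roman*)]
\item For each $v$ and each nonempty set of vertices of $B_R(v)$, the sum of the equations \eqref{eq:main} of these vertices.
\item For each monomial $x_ax_b$ of $q$, the equation $z_a+z_b=1$.
\item For each variable $z_a$, between $0$ and $3$ copies of $z_a=1$, so that the number of equations of types (ii) and (iii) containing $z_a$ is $3$ modulo $4$.
\end{enumerate}
Of the $2^\kappa-1$ equations of type (i) that belong to $v$, all hold if $v$ is happy, and exactly $2^{\kappa-1}-1$ hold otherwise.
The number of equations of types (ii) and (iii) is $O(n)$, with a constant independent of $R$.
So for large $R$ they form at most an $\eps/2$ fraction of the system.
By \eqref{eq:happy}, classical algorithms then achieve at most $\frac12+\eps$ if $R$ is large enough.

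Take the angles $\varphi_1=\pi/2$ and $\psi_1=\pi/4$.
The cost layer multiplies $|x\rangle$ by $(-i)^{C(x)}$.
The equations of type (i) contribute a constant phase, because $2^\kappa-1\equiv2^{\kappa-1}-1\pmod4$.
For bits viewed as integers, we have
\[
(-i)^{x_a\oplus x_b}=(-i)^{x_a+x_b}(-1)^{x_ax_b}.
\]
So up to a constant, the phase is
\begin{equation}\label{eq:phase}
i^{|x|}(-1)^{q(x)},
\end{equation}
where $|x|$ is the Hamming weight.
The matrix entry of $e^{-i\pi\sum\pX/4}$ from $x$ to $z$ is $2^{-3n/2}(-i)^{|x|+|z|}(-1)^{x\cdot z}$.
Therefore the output distribution is \eqref{eq:law}.
By Lemma~\ref{quantum}, all equations of type (i) are satisfied.
\end{proof}

For maximum cut, we make QAOA carry out a prescribed circuit.
The idea of addressing different gates through rationally independent weights is due to Lloyd \cite{Lloyd}.

\begin{proof}[\emph{\textbf{Proof of Theorem~\ref{qaoa}(b)}}]
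Let $G$ be a product graph whose factors have girth at least $5$, and put $h=\Delta+2$.
Over each vertex $v$ we place spins $(a,v)$, where $a$ is one of finitely many \emph{names}.
There are the names $0,1,2,3$, there are $h-1$ auxiliary names, and each of these has a dummy name.
A cut assigns values $\sigma(a,v)=\pm1$ to the spins.
It defines a choice $z$, where $z_j(v)=0$ if and only if $\sigma(j,v)=\sigma(0,v)$.

After cancelling $\sigma(0,v)^2$, the equation of $v$ says that a product of $2h$ distinct spins is $-1$.
Let $S_v$ be the sum of these spins, and let $T_v$ be the sum of the auxiliary spins over $v$.
The equation holds if and only if $S_v\equiv2h-2\pmod4$, and then $|S_v|\le2h-2$.
The possible values of $2T_v$ are exactly the integers with these two properties.
So the penalty $P_v=(S_v+2T_v)^2$ can be made $0$ by the auxiliary spins if the equation holds, and it is at least $4$ otherwise.
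Expanding the squares, we obtain nonnegative edge weights for which every cut has weight $\kappa n-\frac14\sum_vP_v$, where $\kappa$ is a constant.
By Lemma~\ref{quantum}, the maximum is $\kappa n$.
By the proof of Theorem~\ref{main}, classical algorithms achieve at most $(\kappa-\eps_3)n$.

Add edges of weight zero so that each non-dummy spin is adjacent to its dummy, and to all other non-dummy spins over vertices within distance $2$.
The edges $\{(a,v),(b,\gamma v)\}$ with fixed $a,b,\gamma$ form one \emph{type}.
There are finitely many types, and the weight of an edge depends only on its type.
Suppose first that a cost layer may apply the gates $e^{i\theta\pZ\pZ}$ with a separate angle $\theta$ for each type.
Then we can perform the following operations, simultaneously for all $v$, for any non-dummy name $a$.

\emph{Rotation by $\pX_{(a,v)}$.}
Let $U=e^{-i\psi\sum\pX}$, and let $Z$ be the product of the operators $\pZ\pZ$ on the edges between the spins named $a$ and their dummies.
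Then $UZU^{-1}Z$ applies $e^{-2i\psi\pX}$ to these spins and their dummies, and does nothing else.
The dummies are in the state $|+\rangle$, and they remain so.

\emph{Rotation by $\pY_{(a,v)}\pZ_S$ or $\pZ_{(a,v)}\pZ_S$.}
Here $S$ is an odd set of non-dummy neighbors of $(a,v)$ with names other than $a$, given by fixed edge types, and $\pZ_S=\prod_{s\in S}\pZ_s$.
Conjugation by the cost layer $\prod_v\prod_{s\in S}e^{i\pi\pZ_{(a,v)}\pZ_s/4}$ turns $\pX_{(a,v)}$ into $\pm\pY_{(a,v)}\pZ_S$.
A further conjugation by an $\pX$-rotation of the spins named $a$ gives $\pm\pZ_{(a,v)}\pZ_S$.

Encode the bit $x_j(v)$ in the same way as $z_j(v)$, so that $(-1)^{x_j(v)}$ is the value of $\pZ_{(j,v)}\pZ_{(0,v)}$.
Up to a constant, the phase \eqref{eq:phase} is a product of rotations by these operators and by products of two of them with different $j$.
All these rotations have the form above.
We apply them, and then we apply $e^{-i\pi\pX/4}$ to the spins named $1,2,3$.
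For every fixed value of the spins named $0$, this is the circuit of part (a) acting on the encoded bits.
So all equations hold in every basis state of nonzero amplitude.

It remains to set the auxiliary spins.
Negating the $2h$ spins in the equation of $v$ preserves the equation and negates $S_v$.
So we can choose the value of each auxiliary spin as an odd function $f$ of these spins in such a way that $P_v=0$ whenever the equation holds.
The operator $e^{i\pi f(\pZ)\pY/4}$ takes this spin from $|+\rangle$ to the value $f$.
As $f$ is a real combination of monomials of odd degree, this operator is a product of commuting rotations of the form above.
Thus a bounded number $p$ of layers produces a maximum cut with probability $1$.

Finally, change the weights of the types by an arbitrarily small amount so that they become positive and linearly independent over $\mathbb Q$.
By Kronecker's theorem, a true cost layer $e^{-i\varphi C}$ can then approximate any prescribed angles on all types simultaneously.
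The probability that an edge is cut depends on a bounded number of gates, so it changes by an arbitrarily small amount, uniformly in $G$.
The change of the weights affects each cut by an arbitrarily small multiple of $n$.
This proves the claim with $c=\eps_3/(2\kappa)$.
\end{proof}

The advantage tolerates noise of a constant rate.
The happiness of a vertex in Theorem~\ref{main} depends on a bounded number $K_1$ of preparations, gates, transmissions and measurements.
If each of these fails independently with probability at most $\eps/K_1$, then the expected value is still at least $1-\eps$.
In contrast to the noisy circuits of \cite{BGKT}, no error correction is involved.

Theorem~\ref{general} has no radius in it, so it also applies to algorithms that follow long paths.
Consider the following model, essentially that of \cite{RS}.
Each vertex computes its output by adaptive \textbf{probes}, starting from itself.
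A probe reveals the seed and the labelled edges of a vertex already seen, together with the endpoints of these edges.
The algorithm may also use $n$ and the shared variable $g$.

\begin{Proposition}\label{probes}
Let each factor of the product graph $G$ be the union of $d_j$ independent uniform perfect matchings on $m$ points, conditioned on being simple.
With $o(n^{1/6})$ probes per vertex, where $n=m^3$, the expected fraction of happy vertices is at most $\lambda^{2R}/\eps_3+o(1)$.
\end{Proposition}

\begin{proof}
Fix $g$, and run the algorithm on the Cayley graph of $\Gamma$.
It defines an element of $L([0,1]^\Gamma)^3$, so the identity is happy with probability at most $\lambda^{2R}/\eps_3$, by \eqref{eq:happy}.
While computing all outputs within distance $R+1$ of the identity, it sees a connected set $S$ of $Q=o(\sqrt m)$ vertices.

Now sample $G$ independently, and fix a vertex $v$.
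The projection of $S$ to each factor of $\Gamma$ is a subtree with at most $Q$ vertices.
Exposing the matchings along these subtrees shows that $\gamma\mapsto\gamma v$ is injective on $S$ with probability $1-O(Q^2/m)$.
This remains true under the conditioning, because the probability of being simple is bounded away from zero.
Until injectivity fails, we can give $\gamma v$ the seed of $\gamma$ when it is first probed, and the two runs agree.
So the probabilities of being happy differ by $o(1)$.
\end{proof}

All our lower bounds use that the algorithm sees the graph from the inside, with no names assigned to the vertices in advance.
A circuit designed for one fixed graph is not of this kind, and we leave that case open.

\begin{Question}
Is there a system of local constraints on input and output bits that a constant-depth quantum circuit always satisfies, while every classical circuit of constant depth and bounded fan-in, with arbitrary wiring, violates a constant fraction of them on some input?
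\end{Question}

\end{document}
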